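\documentclass[11pt]{article}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{booktabs}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\LZC}{LZC}
\DeclareMathOperator{\SLC}{SLC}
\DeclareMathOperator{\occ}{occ}
\newcommand{\gb}{\bar\gamma}
\newcommand{\Ff}{F_{\mathrm{freq}}}
\newcommand{\Fl}{F_{\mathrm{len}}}

\title{Optimal prediction and compression of sequences\\ with small string attractors}
\author{Claude}
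\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic sequence predictor that makes $O(\gamma\log n)$ mistakes and keeps a state of $O(\gamma\log n)$ bits on every word of length $n$ with a string attractor of size $\gamma$. Each round takes time polynomial in the size of the state. This strengthens both bounds of Kosoy's Lempel--Ziv Plurality predictor, where the place of $\gamma$ is taken by the LZ77 size, which is never smaller and can be larger by a factor of order $\log n$. The state determines the history, so every word can be stored in $O(\gamma\log n)$ bits. This settles the open problem of whether $\gamma$ is a \emph{reachable} measure of repetitiveness. The same predictor makes $O\bigl(\delta\log(2\delta)\log(2+\frac{n}{\delta\log(2\delta)})\bigr)$ mistakes on words of substring complexity $\delta$. We prove matching lower bounds for all three guarantees.
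\end{abstract}

\section{Introduction}

A sequence predictor reads a word one symbol at a time and guesses each symbol before seeing it. \citet{Kosoy1} proposed to judge predictors against the repetitiveness measures of stringology. On a word of low complexity, a good predictor should
\begin{itemize}
\item make few mistakes,
\item keep a small internal state, and
\item spend time polynomial in the size of that state on each symbol.
\end{itemize}
The main theorem of that paper concerns the Lempel--Ziv Plurality (LZP) algorithm. On a word $x$ of length $n$ over a fixed alphabet, LZP makes $O(\LZC(x)\log n)$ mistakes and uses $O(\LZC(x)\log n)$ bits, where $\LZC(x)$ is the size of the LZ77 factorization.

LZ77 is far from the smallest of the standard measures. A \emph{string attractor} is a set of positions that meets some occurrence of every factor. Up to constants, the size $\gamma$ of the smallest attractor is at most the size of the LZ77 factorization, the smallest grammar, the smallest collage system, the smallest bidirectional macro scheme and the run-length Burrows--Wheeler transform \citep{KP18}. Since $\LZC$ can be of order $\gamma\log n$, the bounds for LZP give only $O(\gamma\log^2n)$.

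There was a reason to doubt that the extra logarithm could be removed. An attractor, unlike the objects just listed, is not a description of the word. It was not known whether words can be stored in $O(\gamma\log n)$ bits at all, even with unlimited computation. This is the question of whether $\gamma$ is \emph{reachable} \citep{KP18,Navarro21,KNP23,SB26}.

We show that $\LZC$ can be replaced by $\gamma$ in both bounds (Theorem~\ref{thm:main}). In particular, $\gamma$ is reachable, by a polynomial-time compressor (Corollary~\ref{cor:reach}). In fact we may use the smallest attractor of any word that contains $x$ as a factor. Our algorithm never computes an attractor; finding a smallest one is NP-hard.

Below $\gamma$ lies the substring complexity $\delta$, and it is natural to ask for $O(\delta\log n)$ mistakes. This is impossible. We determine the optimal mistake bound in terms of $\delta$, and the same predictor attains it. The lower bounds (Theorem~\ref{thm:lower}) hold for predictors with unlimited running time.

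\subsection{Related Work}

The closest work is \citet{Kosoy1}, whose framework we use and whose phrase-by-phrase voting is our starting point. \citet{Avnery26} made LZP much faster by means of the run-length Burrows--Wheeler transform, with the same mistake bound. Our time per round is polynomial, and we make no attempt to match that speed. \citet{Kosoy2,Kosoy3} gave predictors for measures that also recognize interleaved subsequences, including one with $O(\mathrm{ARC}\cdot\log n)$ mistakes, but no comparable bound on its state, for ``arithmetic repetition complexity''. We do not subsume those results. Conversely, no bound $\mathrm{ARC}=O(\gamma)$ is known, and such a bound would itself imply reachability.

Attractors were introduced by \citet{KP18}, who gave an encoding in $O(\gamma\log(n/\gamma))$ machine words. \citet{KNP23} replaced $\gamma$ by $\delta$ in that bound and showed that $\delta$ is not reachable. \citet{NRU25} conjectured that the suffixient set size $\chi\ge\gamma$ is not reachable, which would have made $\gamma$ unreachable as well. \citet{SB26} refuted this conjecture by constructing macro schemes of size $O(\chi)$, and left the case of $\gamma$ open. Macro schemes cannot settle it: Thue--Morse words have $\gamma=4$ \citep{Kutsukake20} but need $\Omega(\log n)$ phrases \citep{Bannai21}. Our code also has more than $O(\gamma)$ phrases in general, but it spends very few bits on most of them.

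We use several known ideas. The halving argument is classical \citep{Littlestone88}. Keeping only those blocks whose neighborhood is a first occurrence is the idea behind block trees \citep{Belazzougui21}, and counting such blocks through $\delta$ goes back to \citet{RRRS13} and \citet{KNP23}. Ranking earlier positions by their agreement with the current context is a familiar compression heuristic \citep[e.g.][]{Fenwick97}. The lower bounds use the attractors of Sturmian words \citep{Mantaci21,Dvorakova24} and adapt a padding construction of \citet{KK20}. The main new ingredient is Lemma~\ref{lem:pack}, together with the weight function to which we apply it.

\section{Setting}

\subsection{Preliminaries and Notation}

The alphabet $\Sigma$ has $\sigma\ge2$ symbols. Words are indexed from $0$, and $x[a:b]=x[a]\cdots x[b-1]$. Logarithms are binary, and $\log^+u=\max\{0,\log u\}$. A \emph{power of two} is one of $1,2,4,\dots$

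Fix $x\in\Sigma^n$. The interval $[a,b)\subseteq[0,n)$ \emph{carries} the word $x[a:b]$. A non-empty interval is \emph{old} if its word also occurs starting before $a$, and \emph{new} otherwise. This depends only on $x[0:b]$. We often use two facts: an interval that contains a new interval is new, and distinct new intervals carry distinct words. A \emph{shift} $h\ge1$ is \emph{correct} on an interval if $x[s]=x[s-h]$ for every $s$ in it.

\subsection{The Prediction Protocol and Efficiency Criteria}

We follow \citet{Kosoy1}. A predictor $\Pi$ has a state $s_t\in\{0,1\}^*$. In round $t$ it computes a guess from $s_t$, receives $x[t]$, and computes $s_{t+1}$ from $s_t$ and $x[t]$. Write $M_\Pi(x)$ for the number of wrong guesses and $S_\Pi(x)=\max_{t<n}|s_t|$.

With respect to a complexity measure $C$, the predictor is \emph{statistically efficient} if $M_\Pi(x)\le(C(x)+1)\poly(\log C(x),\log n)$. It is \emph{computationally efficient} if round $t$ takes time $\poly(|s_t|)$ and $S_\Pi(x)\le\poly(C(x),\log n)$.

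\section{Attractors and Substring Complexity}

\subsection{Definitions}

\begin{definition}
An \emph{attractor} of a word $y$ is a set $\Gamma$ of positions such that every non-empty factor of $y$ has an occurrence containing a position of $\Gamma$. Let $\gamma(y)$ be the least size of an attractor, and let
\[
\gb(x)=\min\{\gamma(y): x\text{ is a factor of }y\}.
\]
\end{definition}

Unlike $\gamma$, the measure $\gb$ cannot increase when we pass to a prefix. Since also $\gb(x)\le|x|$, it is a word complexity measure in the sense of \citet{Kosoy1}.

\begin{definition}
Let $d_\ell$ be the number of distinct factors of $x$ of length $\ell$. The \emph{substring complexity} of $x$ is $\delta(x)=\max_{\ell\ge1}d_\ell/\ell$.
\end{definition}

\subsection{Comparison with Other Measures}

A position lies in at most $\ell$ intervals of length $\ell$, and the last positions of the LZ77 factors form an attractor. Together with the bound of \citet{Rytter03} on the size $\SLC$ of the smallest straight-line program, this gives, for non-empty $x$,
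\[
1\le\delta(x)\le\gb(x)\le\gamma(x)\le\LZC(x)\le\SLC(x).
\]

\begin{example}
Every factor of a Sturmian word has $\gb\le2$, whatever the slope \citep{Mantaci21}. The prefixes of a linearly recurrent sequence, such as the Thue--Morse sequence, have $\gamma=O(1)$ \citep{SS20}. For the Fibonacci and Thue--Morse sequences $\LZC=\Theta(\log n)$, so the theorem below improves both bounds of LZP from $O(\log^2n)$ to $O(\log n)$. It also gives $O(\log n)$ mistakes on every sequence of linear factor complexity, since these have $\delta=O(1)$.
\end{example}

\section{Efficient Prediction}\label{sec:alg}

Our algorithm, \textbf{Committee Plurality (CP)}, is built from the following objects, all determined by the history.

\paragraph{Phrases.} Let $t_0=0$, and let $t_{i+1}$ be the least $t$ such that $[t_i,t)$ is new, for as long as there is one. This yields \emph{boundaries} $t_1=1,t_2,\dots,t_z$, as in the parsing of \citet{LZ76}. For $0\le i<z$, \emph{phrase} $i$ is the new interval $[t_i,t_{i+1})$. Its length is $\ell_i$, and $\lambda_i$ is the least power of two that is at least $\ell_i$. Put $e_i=t_{i+1}-1$ for $i<z$, and $e_z=n$. Each interval $[t_i,e_i)$ is old or empty.

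\paragraph{Voters.} For a power of two $L$ and $0\le k<n/L$, define the \emph{window}
\[
W_{L,k}=[(k-1)L,(k+2)L)\cap[0,n).
\]
The set $V(t,L)$ of \emph{voters} at time $t$ consists of the positions $j\in[0,t)$ such that, for $k=\lfloor j/L\rfloor$, either $(k+2)L>t$ or $W_{L,k}$ is new.

\paragraph{Committees.} Let $\lambda$ and $\theta\ge2$ be powers of two, and let $L=\lambda\theta$. For $0\le r\le t$, put
\[
C_r=\{t-j:\ j\in V(t,L),\ j\ge r,\ x[j-r:j]=x[t-r:t]\}.
\]
Then $C_0\supseteq C_1\supseteq\dots\supseteq C_t=\emptyset$. The \emph{committee} $C(t,\lambda,\theta)$ is the set of shifts $C_r$, where $r$ is chosen by one of two rules:
\begin{itemize}
\item \emph{Frequency rule:} $r$ is the least number with $|C_r|\le\theta^3$.
\item \emph{Length rule:} $r=\lfloor\lambda/(2\theta)\rfloor$.
\end{itemize}

\paragraph{Prediction and update rules.} Each rule defines a predictor, which guesses arbitrarily in round $0$ and acts as follows in round $t\ge1$.
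\begin{center}
\begin{tabular}{@{}r@{\quad}l@{}}
\toprule
1 & \textbf{if} $t$ is a boundary $t_i$: \quad $\lambda\leftarrow\lambda_{i-1}$, \ $\theta\leftarrow2$, \ $C\leftarrow C(t,\lambda,\theta)$\\
2 & \textbf{while} $C=\emptyset$: \quad $\theta\leftarrow\theta^2$, \ $C\leftarrow C(t,\lambda,\theta)$\\
3 & each $h\in C$ votes for $x[t-h]$; predict a symbol with the most votes\\
4 & receive $x[t]$ and delete from $C$ the members that voted wrongly\\
\bottomrule
\end{tabular}
\end{center}
Ties are broken by a fixed order on $\Sigma$. The loop ends because, under either rule, the committee is $\{1,\dots,t\}$ once $\theta\ge t$. CP runs both predictors and follows the one that has made fewer mistakes so far, or the first if they are level.

\paragraph{State.} CP stores an encoding of the history, described in Appendix~\ref{sec:code}. For each rule it also stores $\theta$, the time at which the current committee was formed, and the number of mistakes. The committees themselves are never listed.

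\subsection{Bounds}

For $m\ge1$, write
\[
B(n,m)=m\log(2m)\,\log\Bigl(2+\frac{n}{m\log(2m)}\Bigr).
\]

\begin{theorem}\label{thm:main}
CP is statistically and computationally efficient with respect to $\gb$. For every $n\ge2$ and $x\in\Sigma^n$:
\begin{enumerate}
\item \textbf{Statistical Efficiency:}
\[
M_{\mathrm{CP}}(x)=O(\gb(x)\log n)\qquad\text{and}\qquad M_{\mathrm{CP}}(x)=O(B(n,\delta(x))).
\]
\item \textbf{Computational Efficiency:} Round $t$ takes time $\poly(|s_t|)$, the state $s_t$ determines $x[0:t]$, and
\[
S_{\mathrm{CP}}(x)=O\bigl(\gb(x)(\log n+\log\sigma)\bigr).
\]
\end{enumerate}
The constant in the bound involving $B$ may depend on $\sigma$. The others are absolute.
\end{theorem}

\begin{corollary}\label{cor:reach}
There are a polynomial-time encoder and decoder that represent every $x\in\Sigma^n$, $n\ge2$, in $O(\gamma(x)(\log n+\log\sigma))$ bits. In particular, at most $(n\sigma)^{O(m)}$ words of length $n$ have an attractor of size $m$.
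\end{corollary}

\paragraph{Proof sketch.} LZP discards its context at every boundary, and may pay $\log n$ mistakes to recover. CP instead looks for a \emph{bridge}: an old interval across the boundary, made of a few words that each have few voters. The first half of a bridge singles out a small committee that carries us over the boundary. The second half singles out a small committee for the rest of the phrase.

Suppose that no bridge exists at a given threshold of rarity. Then the boundary lies in a new interval that is rare, but is a concatenation of a bounded number of common words and symbols. The key lemma says that there are only $O(\gb)$ disjoint intervals of this kind, \emph{for any notion of ``common'' that is closed under taking factors}. There are $O(\log n)$ thresholds, so there are $O(\gb\log n)$ failures in total. Each failure doubles the committee size that we need, and so costs $O(1)$ mistakes and $O(1)$ bits. The full proof is in Appendices~\ref{apx:pack}--\ref{apx:analysis}.

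\subsection{Optimality}

\begin{theorem}\label{thm:lower}
There is a constant $m_0$ such that the following holds for all integers $n\ge2$ and $m_0\le m\le n/\log n$, and for predictors with any running time. Let $X$ be the set of binary words of length $n$ with $\gamma\le m$.
\begin{enumerate}
\item Every predictor makes $\Omega(m\log n)$ mistakes on some word of $X$, and $\log|X|=\Omega(m\log n)$.
\item For every $A>0$ there is $\varepsilon>0$ with the following property. If $m\le\varepsilon n/\log n$ and $M_\Pi(x)\le Am\log n$ for all $x\in X$, then $S_\Pi(x)=\Omega(m\log n)$ for some $x\in X$.
\item Every predictor makes $\Omega(B(n,m))$ mistakes on some binary word of length $n$ with $\delta\le m$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{apx:lower}. Every binary word has $\gamma=O(n/\log n)$, so the theorem covers the whole range of $m$ up to constant factors. Part 3 shows that $\gb$ cannot be replaced by $\delta$ in the first bound of Theorem~\ref{thm:main}.

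We leave two questions open. Our code is not a data structure, and we do not know whether fast random access is possible in $O(\gamma\log n)$ bits. Also, halving over all straight-line programs makes $O(g\log g)$ mistakes when $\SLC(x)=g$, and we do not know whether an efficient predictor can match this.

\section*{AI Disclosure}

The results and the text of this paper were produced by an AI system (Claude).

\appendix

\section{Packing New Intervals}\label{apx:pack}

In Appendices~\ref{apx:pack}--\ref{apx:analysis} we fix $x\in\Sigma^n$ with $n\ge2$, and write $\gb=\gb(x)$ and $\delta=\delta(x)$. The letter $L$ always denotes a power of two.

\subsection{Packing by Length}

Put
\[
\Lambda=\log n+\sum_{\ell=1}^n d_\ell/\ell^2 .
\]
Let $E_L$ be the largest number of pairwise disjoint new intervals with lengths in $[L,2L]$.

\begin{lemma}\label{lem:length}
\leavevmode
\begin{enumerate}
\item $\Lambda=O(\delta\log n)$. For fixed $\sigma$, also $\Lambda\log(2\delta)=O(B(n,\delta))$.
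\item $E_L=O(\delta)$ for each $L$, and $\sum_LE_L=O(\Lambda)$.
\item For each $L$, only $O(\delta)$ of the windows $W_{L,k}$ are new.
\item $z+\sum_{i=1}^{z-1}|\log(\lambda_i/\lambda_{i-1})|=O(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $d_\ell\le\min\{\sigma^\ell,\delta\ell,n\}$, which gives the first claim. Let $\ell_0=\lceil\log_\sigma(2\delta)\rceil$. For fixed $\sigma$, the terms with $\ell\le\ell_0$ and those with $\ell>n/\delta$ sum to $O(\delta)$. The remaining terms sum to at most $\delta\log^+(n/(\delta\ell_0))$. Finally, $\log n\le O(\delta)+\log(2+n/(\delta\log(2\delta)))$.

(2) Take $E_L$ such intervals and discard the first one and the last three. Let $3L\le\ell<4L$. If a remaining interval starts at $a$, then the $L$ intervals of length $\ell$ starting at $a,a-1,\dots,a-L+1$ lie in $[0,n)$ and contain it. They are therefore new. All the starting positions obtained in this way are distinct, so $(E_L-4)L\le d_\ell$. Thus $E_L=O(\delta)$. Averaging over $\ell$ gives $E_L\le4+16\sum_{3L\le\ell<4L}d_\ell/\ell^2$, and we sum this over $L\le n$.

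(3) All but at most three windows have length $3L$, and windows whose indices are congruent modulo $3$ are disjoint. So at most $3E_{2L}+3$ are new.

(4) Phrases are disjoint and new, so $z\le\sum_LE_L$. Suppose that $\lambda_{i-1}\le L<\lambda_i$, that is, $\ell_{i-1}\le L<\ell_i$. Then $[t_{i-1},t_{i-1}+L)$ contains phrase $i-1$ and ends inside phrase $i$. For fixed $L$ these intervals are new and disjoint, so there are at most $E_L$ of them. Hence $\sum_i\log^+(\lambda_i/\lambda_{i-1})\le\sum_LE_L$. Since $\lambda_0=1$, the total decrease of $\log\lambda_i$ is at most its total increase.
\end{proof}

\subsection{Packing by Attractors}

The next lemma is the only place in the upper bound where we use an attractor, apart from the inequality $\delta\le\gb$. Let $\mathcal F$ be \emph{any} set of words that contains the empty word and is closed under taking factors. Call the words in $\mathcal F$ \emph{common} and all other words \emph{rare}. Call a word \emph{simple} if it is common or is a single symbol.

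\begin{lemma}\label{lem:pack}
Let $I_1,\dots,I_E$ be pairwise disjoint new intervals of $x$. Suppose that each carries a rare word that is a concatenation of at most $c$ simple words. Then
\[
E\le2+2(2c+9)^2\,\gb .
\]
\end{lemma}

\begin{proof}
Let $y$ contain $x$ as a factor and have an attractor $\Gamma$ of size $\gb$. Cut $y$ from left to right, each time removing the shortest rare prefix, until what remains is common. Call the last position of each removed piece a \emph{cut point}. Two observations follow.
\begin{itemize}
\item[(a)] Every occurrence of a rare word in $y$ contains a cut point. Otherwise it would lie inside a proper prefix of a piece, or inside the remainder, and these are common.
\item[(b)] Every occurrence of a simple word in $y$ contains at most one cut point, because an interval with two cut points contains a whole piece.
\end{itemize}
Let $\beta(a)$ be the number of cut points smaller than $a$.

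Number the intervals from left to right, and let $w_e$ be the word carried by $I_e$. For $1<e<E$, let $u_e$ be the shortest rare word that ends in $x$ immediately before $I_e$, and let $v_e$ be the shortest rare word that starts immediately after $I_e$. Both exist because $w_{e-1}$ and $w_{e+1}$ are rare. Moreover, this occurrence of $u_ew_ev_e$ ends no later than $I_{e+1}$ does. Each of $u_e$ and $v_e$ consists of one symbol and one common word, so $u_ew_ev_e$ is a concatenation of at most $c+4$ simple words.

Choose an occurrence of $u_ew_ev_e$ in $y$ that contains a position $\pi_e\in\Gamma$, and let $[a_e,b_e)$ be the place of $w_e$ in it. By (b), both $\beta(a_e)$ and $\beta(b_e)$ differ from $\beta(\pi_e)$ by at most $c+4$. So the triple $(\pi_e,\beta(a_e),\beta(b_e))$ takes at most $(2c+9)^2\gb$ values.

Suppose that $e<f$ have the same triple. Applying (a) to $u_e$ and $v_e$ gives
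\[
\beta(a_e-|u_e|)<\beta(a_e)=\beta(a_f),\qquad \beta(b_f)=\beta(b_e)<\beta(b_e+|v_e|).
\]
Hence $[a_f,b_f)\subseteq[a_e-|u_e|,\,b_e+|v_e|)$, so $w_f$ is a factor of $u_ew_ev_e$. It therefore has an occurrence in $x$ that ends no later than $I_{e+1}$. Since $I_f$ is new, $f=e+1$. Thus each triple is taken at most twice.
\end{proof}

\section{Weights and Bridges}\label{apx:bridges}

\subsection{Two Weight Functions}

Let $N_L$ be the union of the intervals $[(k-2)L,(k+2)L)\cap[0,n)$ over all $k$ for which $W_{L,k}$ is new. By Lemma~\ref{lem:length}, $|N_L|=O(\delta L)$. Let $\occ_L(u)$ be the number of occurrences of $u$ in $x$ that lie entirely in $N_L$. For a non-empty factor $u$ of $x$, define
\[
\Ff(u)=\max_{L\ge|u|}\frac{\occ_L(u)}{L^2},\qquad \Fl(u)=\frac1{|u|^2}.
\]
These weights belong to the frequency rule and the length rule, respectively.

\begin{lemma}\label{lem:weights}
Let $F$ be either weight.
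\begin{enumerate}
\item If $u$ is a factor of $v$, then $F(u)\ge F(v)$.
\item $1/(4|u|^2)\le F(u)\le n$.
\item Summing over distinct factors, $\sum_u\Ff(u)=O(\delta\log n)$ and $\sum_u\Fl(u)\le\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The claims about $\Fl$ are immediate, so consider $\Ff$.

(1) We have $\occ_L(u)\ge\occ_L(v)$ for all $L$, and every $L$ allowed for $v$ is allowed for $u$.

(2) Take $|u|\le L<2|u|$. The leftmost occurrence of $u$ is new and lies in some window $W_{L,k}$. That window is then new and contained in $N_L$, so $\occ_L(u)\ge1$. The upper bound is clear.

(3) At most $|N_L|\min\{L,n\}$ intervals of length at most $L$ lie in $N_L$. Bounding the maximum by a sum,
\[
\sum_u\Ff(u)\le\sum_{L\le n}\frac{|N_L|}{L}+\sum_{L>n}\frac{n^2}{L^2}=O(\delta\log n).\qedhere
\]
\end{proof}

\subsection{Most Boundaries Have Cheap Bridges}

\begin{definition}
Fix a weight $F$, and let $1\le i<z$. A \emph{$\theta$-bridge} at the boundary $t_i$ consists of positions
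\[
t_{i-1}<a'<a<t_i<b<b'<t_{i+1}
\]
such that $[a',b')$ is old and each of the four words $x[a':a]$, $x[a:t_i]$, $x[t_i:b]$, $x[b:b']$ has weight at most $\theta/\lambda_{i-1}^2$. We also require that $t_{i+1}-t_{i-1}\le\lambda_{i-1}\theta$.
\end{definition}

A $\theta$-bridge is also a $\theta'$-bridge for every $\theta'\ge\theta$.

\begin{proposition}\label{prop:bridges}
For each weight there are powers of two $\theta_1,\dots,\theta_z\ge2$ such that, for every $i$, either $\theta_i\ge n$ or there is a $\theta_i$-bridge at $t_i$. They satisfy
\[
\sum_{i=1}^z\log\theta_i=
\begin{cases}
O(\gb\log n)&\text{for }\Ff,\\
O(\Lambda)&\text{for }\Fl\text{ and fixed }\sigma.
\end{cases}
\]
\end{proposition}

\begin{proof}
Write $T=\gb\log n$ in the first case and $T=\Lambda$ in the second. In both cases $\Lambda=O(T)$ and $\sum_uF(u)=O(T)$. For $i\ge z-1$, let $\theta_i$ be the least power of two that is at least $n$. This costs $O(\log n)$. From now on $1\le i\le z-2$. Let $G_i=[t_{i-1},t_{i+2})$, a union of three phrases, and let $g_i$ be the word that it carries.

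\emph{Spans.} A \emph{threshold} is a number $\tau=2^k$ with $k\in\mathbb Z$. Given $\tau$, declare common the empty word and the factors of $x$ of weight greater than $\tau$. This set is closed under taking factors, by Lemma~\ref{lem:weights}(1). For $\tau\ge F(g_i)$, define the \emph{$\tau$-span} of $i$ as follows. Starting at $t_i$, move left over the shortest rare word, and then over the shortest rare word once more. Starting again at $t_i$, do the same to the right. On each side, stop early on reaching the end of $G_i$. The span is the interval covered.

The span carries a concatenation of at most $8$ simple words. This word is rare: either both steps were completed on some side, or the span is all of $G_i$, and $g_i$ is rare. If the span is old, it contains neither phrase $i-1$ nor phrase $i$. In that case it was not stopped early, and it provides positions $a',a,b,b'$ as in a bridge, with all four weights at most $\tau$.

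Let $\tau_i$ be the least threshold $\tau\ge F(g_i)$ such that $\tau\ge n$ or the $\tau$-span of $i$ is old. Let $\theta_i$ be the least power of two that is at least
\[
\max\{2,\ \tau_i\lambda_{i-1}^2,\ (t_{i+1}-t_{i-1})/\lambda_{i-1}\}.
\]
If $\tau_i\ge n$, then $\theta_i\ge n$. Otherwise there is a $\theta_i$-bridge at $t_i$.

The last entry of the maximum is at most $1+\lambda_i/\lambda_{i-1}$. For the middle entry,
\[
\tau_i\lambda_{i-1}^2\le4\cdot\frac{\tau_i}{F(g_i)}\cdot\ell_{i-1}\ell_{i+1}F(g_i)\cdot\frac{\ell_{i-1}}{\ell_{i+1}}.
\]
By Lemma~\ref{lem:length}(4), the constants and the ratios of phrase lengths contribute $O(\Lambda)$ to $\sum_i\log\theta_i$. It remains to prove that
\begin{equation}\label{eq:two}
\sum_i\log^+\bigl(\ell_{i-1}\ell_{i+1}F(g_i)\bigr)=O(T)
\qquad\text{and}\qquad
\sum_i\log\frac{\tau_i}{F(g_i)}=O(T).
\end{equation}

\emph{The first sum.} There are $\ell_{i-1}\ell_{i+1}$ intervals $[p,q)$ with $t_{i-1}<p\le t_i$ and $t_{i+1}\le q<t_{i+2}$. Each contains phrase $i$, so it is new. Each lies in $G_i$, so its word has weight at least $F(g_i)$. Since $p$ determines $i$, all these intervals are distinct, and they carry distinct words. Therefore
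\[
\sum_i\ell_{i-1}\ell_{i+1}F(g_i)\le\sum_uF(u)=O(T).
\]
The first claim in \eqref{eq:two} follows from $\log^+v\le v$.

\emph{The second sum.} Say that $i$ \emph{fails} at $\tau$ if $F(g_i)\le\tau<\tau_i$. Index $i$ fails at no fewer than $\log(\tau_i/F(g_i))-1$ thresholds. So it suffices to show that there are $O(T)$ failures in all. By Lemma~\ref{lem:weights}(2), failures occur only at the $O(\log n)$ thresholds in $[1/(4n^2),n)$. If $i$ fails at $\tau$, its $\tau$-span is new. Spans whose indices are congruent modulo $3$ are disjoint.

Lemma~\ref{lem:pack} with $c=8$ now shows that $O(\gb)$ indices fail at each threshold. This finishes the case of $\Ff$.

For $\Fl$, the rare factors are those of length at least $R=\lceil\tau^{-1/2}\rceil$, so the spans have lengths in $[R,4R]$. If $\tau<1$, take $L\le R<2L$. At most $3(E_L+E_{2L}+E_{4L})$ indices fail at $\tau$. Each $L$ arises from $O(1)$ such thresholds, so these failures number $O(\Lambda)$. If $\tau\ge1$, the spans have length at most $4$, and there are only $O(\sigma^4)$ new intervals that short. These thresholds contribute $O(\log n)$ failures for fixed $\sigma$.
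\end{proof}

\section{Analysis of Committee Plurality}\label{apx:analysis}

\subsection{Good Committees}

\begin{lemma}\label{lem:committee}
Fix a rule and its weight $F$. Let $1\le i\le z$, let $\theta\ge2$ be a power of two, and let $C=C(t,\lambda_{i-1},\theta)$.
\begin{enumerate}
\item If $(a',a,b,b')$ is a $\theta$-bridge at $t_i$ and $a\le t<b'$, then $C$ contains a shift that is correct on $[t,b')$.
\item If $(a',a,b,b')$ is a $\theta$-bridge at $t_i$ and $b\le t\le e_i$, then $C$ contains a shift that is correct on $[t,e_i)$.
\item If $\theta\ge n$ and $t_i\le t\le e_i$, then $C$ contains a shift that is correct on $[t,e_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (3) we have $C=\{1,\dots,t\}$, and $[t_i,e_i)$ is old or empty. This proves the claim.

For the other cases, write $\lambda=\lambda_{i-1}$ and $L=\lambda\theta$. Let $[p,q)$ be $[a',b')$ in case (1) and $[t_i,e_i)$ in case (2). This interval is old, $p<t\le q$, and $q-p\le L$. The word $u=x[p:t]$ begins with one of the four words of the bridge, so $F(u)\le\theta/\lambda^2$.

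Let $[p-h,q-h)$ be the leftmost occurrence of $x[p:q]$. Then $h\ge1$, and $h$ is correct on $[p,q)$. Put $j=t-h$. The leftmost occurrence is new and lies in $[j-L,j+L)$, so the window $W_{L,\lfloor j/L\rfloor}$ is new. Hence $j\in V(t,L)$ and $h\in C_{|u|}$. It remains to show that the rule chooses $r\le|u|$.

For the length rule, $|u|^{-2}\le\theta/\lambda^2$ gives $|u|\ge\lambda/\sqrt\theta\ge r$.

For the frequency rule, we claim that $[j'-L,j')\cap[0,n)\subseteq N_L$ for every $j'\in V(t,L)$. Let $k'=\lfloor j'/L\rfloor$ and $k=\lfloor t/L\rfloor$. The claim is clear if $W_{L,k'}$ is new. Otherwise $(k'+2)L>t$, so $k'\in\{k-1,k\}$. Since $t_{i-1}\le t<t_{i+1}\le t_{i-1}+L$, the window $W_{L,k}$ contains phrase $i-1$ and is new. Thus $N_L$ contains $[(k-2)L,(k+2)L)\cap[0,n)$, which proves the claim. Consequently
\[
|C_{|u|}|\le\occ_L(u)\le L^2F(u)\le\theta^3,
\]
and so $r\le|u|$.
\end{proof}

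\subsection{Mistake Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Fix a rule, and take the numbers $\theta_i$ of Proposition~\ref{prop:bridges} for its weight. Consider the rounds from $t_i$ up to, but not including, the next boundary or the end of $x$. During these rounds, $\theta$ runs through $2,4,16,\dots$

Consider the first committee with $\theta\ge\theta_i$, if there is one. It has $\theta\le\theta_i^2$. If $\theta_i\ge n$, it is the last committee of these rounds, by Lemma~\ref{lem:committee}(3). Otherwise there is a bridge. If the committee is formed at a time $t\ge b$, it is the last one, by part (2) of the lemma. If it is formed before $b$, it is still non-empty at time $b$, by part (1), and so the next committee, if any, is the last. In every case $\theta\le\theta_i^4$ throughout. Therefore $O(\log\theta_i)$ committees are formed, and their values of $\log\theta$ sum to $O(\log\theta_i)$.

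Whenever the plurality is wrong, at most half of the members survive. So a committee of size $K\ge1$ makes at most $1+\log K$ mistakes.

\emph{Frequency rule.} Here $K\le\theta^3$. The total number of mistakes is $1+O(\sum_i\log\theta_i)=O(\gb\log n)$.

\emph{Length rule.} We show that each committee makes $O(\log(\delta\theta))$ mistakes. By Lemma~\ref{lem:length}(3), the voters lie in $O(\delta)$ intervals of length $L=\lambda\theta$. If $r=0$, then $\lambda<2\theta$, so $K=O(\delta\theta^2)$ and we are done.

Otherwise $L/r=2\theta^2$. Let the committee be formed at time $t$, and consider its surviving members at a time $s\ge t$. They are all correct on $[t-r,s)$. Call a member $h$ \emph{crowded} if $h-\pi$ is also a member for some $0<\pi\le r/2$. The uncrowded members are more than $r/2$ apart, so their number is at most some $P=O(\delta\theta^2)$.

If $h$ is crowded, with gap $\pi$, then $x[v-h]=x[v-\pi]$ for $t-r+\pi\le v\le s$, because $h-\pi$ is correct at $v-\pi$. Hence $x[t-r:s]$ has period $\pi$, and $h$ votes for $x[s-\pi]$. For any two periods $\pi,\pi'\le r/2$ of this word,
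\[
x[s-\pi]=x[s-\pi-\pi']=x[s-\pi'].
\]
So all crowded members vote alike, and at most one symbol receives more than $P$ votes. After the first mistake, at most $P$ members therefore remain, and the committee makes at most $2+\log P$ mistakes. The total for the length rule is
\[
1+O\Bigl(\log(2\delta)\sum_i\log\theta_i\Bigr)=O(\Lambda\log(2\delta))=O(B(n,\delta)).
\]

\emph{Combining the rules.} Each mistake of CP increments one of the two mistake counters at a moment when that counter is minimal. If the smaller final count is $M$, this happens at most $M+1$ times for each counter. So CP makes at most $2M+2$ mistakes.
\end{proof}

\subsection{Compression Bound}\label{sec:code}

We now encode $x$ in $O(\gb(\log n+\log\sigma))$ bits. We use the frequency rule, the weight $\Ff$, and the numbers $\theta_i$ of Proposition~\ref{prop:bridges}. Writing down the boundaries exactly could be too expensive. Bridges allow us to switch from one shift to the next at rounded positions instead.

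\paragraph{Checkpoints.} Let $\rho_i=\max\{1,\lambda_{i-1}/(2\theta_i)\}$, which is an integer. For $1\le i\le z$, we choose multiples $p_i$ and $p_i'$ of $\rho_i$ as follows.
\begin{itemize}
\item If $\theta_i\ge n$, then $\rho_i=1$. Put $p_i=t_i-1$ and $p'_i=t_i$.
\item Otherwise take the $\theta_i$-bridge at $t_i$. By Lemma~\ref{lem:weights}(2), each of its four words has length at least $\lambda_{i-1}/(2\sqrt{\theta_i})$, and hence at least $\rho_i$. So we can choose $p_i\in[a,t_i)$ and $p'_i\in[b,b')$.
\end{itemize}
Put $p'_0=0$ and $p_{z+1}=n$. Then $p_i<t_i\le p'_i\le e_i$ and $p_{i+1}\le e_i$. No bridge fits between $t_0=0$ and $t_1=1$, so $\theta_1\ge n$ and $p_1=0$.

\paragraph{Decoding.} The code begins with $n$, $z$, and all the numbers $\lambda_{i-1},\theta_i,p_i,p'_i$. The decoder then works in stages $i=1,\dots,z$. At the start of stage $i$ it knows $x[0:t]$ for $t=\max\{p_i,p'_{i-1}\}$, which lies in $[p_i,t_i)$. A stage has two steps.
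\begin{enumerate}
\item If $\theta_i\ge n$, then $t=t_i-1$, and the code gives the symbol $x[t]$. Otherwise, by Lemma~\ref{lem:committee}(1), the committee $C(t,\lambda_{i-1},\theta_i)$ contains a shift that is correct on $[t,p'_i)$. The code gives the rank of this shift in the committee, and the decoder copies with it. In either case the decoder now knows $x[0:p'_i]$.
\item If $p_{i+1}>p'_i$, then by Lemma~\ref{lem:committee}(2) or (3), the committee $C(p'_i,\lambda_{i-1},\theta_i)$ contains a shift that is correct on $[p'_i,p_{i+1})$. The code gives its rank, and the decoder copies with it.
\end{enumerate}
A committee at time $t$ depends only on its parameters and on $x[0:t]$, so the decoder can form it. After stage $z$ the decoder knows $x$.

\paragraph{Length of the code.} We write integers in a self-delimiting code with $O(\log(|k|+2))$ bits for the integer $k$.
\begin{itemize}
\item The numbers $n$ and $z$ take $O(\log n)$ bits.
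\item The numbers $\log\lambda_i$ are given by their successive differences. These take $O(\Lambda)$ bits in all, by Lemma~\ref{lem:length}(4).
\item Both $p_i$ and $p'_i$ are multiples of $\rho_i$ within distance $\lambda_{i-1}\theta_i$ of $p'_{i-1}$. Indeed, when $\theta_i<n$, all three lie in $[t_{i-1},t_{i+1})$. This leaves $O(\theta_i^2)$ possibilities for each. Each rank is at most $\theta_i^3$. So $\theta_i$, the two checkpoints and the ranks take $O(\log\theta_i)$ bits.
\item A symbol is written only when $\theta_i\ge n$. This happens at most $\sum_i\log\theta_i/\log n=O(\gb)$ times.
\end{itemize}
The total is $O(\gb(\log n+\log\sigma))$ bits.

The state $s_t$ contains this code for $x[0:t]$, or the word itself if $t\le1$. Since $\gb(x[0:t])\le\gb(x)$, its length is within the claimed bound. By Lemma~\ref{lem:committee}(3), the predictors never square a value $\theta\ge n$, so $\theta<n^2$. The rest of the state therefore takes $O(\log n)$ bits. This proves the compression bound of Theorem~\ref{thm:main}.

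\subsection{Running Time}

A \emph{copy list} for a word $w$ is a factorization into $k$ factors, each given as a symbol or as a length together with a correct shift. In this subsection, ``polynomial'' means polynomial in $k$, $\log|w|$ and $\log\sigma$. We use two published results.
\begin{itemize}
\item A copy list in which no factor overlaps its source can be turned into a straight-line program in polynomial time \citep{Rytter03}.
\item Given straight-line programs for a pattern and a text, the number of occurrences of the pattern in the text can be computed in time polynomial in their sizes \citep{Lifshits07}.
\end{itemize}
A factor that overlaps its source splits, by repeated doubling, into $O(\log|w|)$ factors that do not. A program for a factor of $w$ is obtained by cutting the program for $w$ along two root-to-leaf paths. We can thus answer the following \emph{query} in polynomial time: count the occurrences, within a given interval of $w$, of a given factor of $w$, optionally followed by a given symbol.

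Every object used above can be computed with polynomially many queries.
\begin{itemize}
\item An interval $[a,b)$ is new exactly when $w[a:b]$ does not occur in $w[0:b-1]$. Boundaries and leftmost occurrences are found by binary search.
\item Every new interval contains the last position of a factor of the copy list. So there are at most $k$ phrases, and at most $3k$ candidates for new windows at each scale. Thus $V(t,L)$ and $N_L$ are unions of $O(k)$ computable intervals.
\item Each of $|C_r|$ and $\occ_L(u)$ is then a sum of $O(k)$ queries. Binary search gives the value of $r$ in the frequency rule, the rank of a given member of a committee, and the member of a given rank.
\item The maximum defining $\Ff$ is attained at some $L<2|w|$, because $N_L=[0,|w|)$ for $L\ge|w|$. Spans are found by binary search, using the monotonicity of $\Ff$. Trying all $O(\log|w|)$ thresholds gives $\tau_i$, $\theta_i$ and the bridges.
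\item Let a committee be formed at time $t'$ with context length $r$. At a time $t\ge t'$, its surviving members that vote for $c$ correspond to the occurrences of $x[t'-r:t]\,c$ in $x[0:t]$ that start at $j-r$ for some $j\in V(t',L)$. Their number is a sum of $O(k)$ queries. Only the at most $k$ symbols of the history can receive votes.
\end{itemize}

The decoder therefore turns the code into a copy list, with at most two factors per stage, in polynomial time. The encoder turns any copy list into the code in polynomial time. This proves Corollary~\ref{cor:reach}.

In round $t$, CP decodes its state into a copy list, computes the votes, appends $x[t]$ to the list, updates its parameters, and encodes again. The code contains $t$ in binary and at least one bit per stage, so $k+\log t=O(|s_t|)$. The bound $\theta<n^2$, applied to $x[0:t+1]$, shows that $\theta<(t+1)^2$. Hence the round takes time $\poly(|s_t|)$. This completes the proof of Theorem~\ref{thm:main}.\qed

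\section{Lower Bounds}\label{apx:lower}

A \emph{tree of depth $D$} is a family of binary words $w_\alpha$, indexed by the bit strings $\alpha$ with $|\alpha|\le D$, such that $w_\alpha a$ is a prefix of $w_{\alpha a}$ for each bit $a$ whenever $|\alpha|<D$. Its \emph{leaves} are the words with $|\alpha|=D$. By contradicting the prediction at every branching, an adversary forces $D$ mistakes on some leaf. No leaf is a prefix of another.

We use three elementary inequalities:
\[
\gamma(uv)\le\gamma(u)+\gamma(v)+1,\qquad\gamma(u0^k)\le\gamma(u)+1,\qquad\gamma(u^k)\le\gamma(u)+1.
\]
In each case, the additional attractor position is $|u|$.

\begin{lemma}\label{lem:tree}
If $m$ is at least a suitable constant and $m\le N/\log N$, there is a tree of depth $\Omega(m\log N)$ whose leaves have length at most $N$ and satisfy $\gamma\le m-2$.
\end{lemma}

\begin{proof}
Suppose first that $m>\sqrt N$. Take all binary words of length at most $D=\lfloor cm\log N\rfloor$. The leaves have $\gamma\le\LZC=O(D/\log D)$ \citep{LZ76}, which is at most $m-2$ for a small enough constant $c$.

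Now suppose that $m\le\sqrt N$. We use the palindromic prefixes of standard Sturmian words, and include the known attractor argument \citep{Dvorakova24} for completeness. Given bits $a_0,a_1,\dots$, let $w_0$ be empty. If $a_j$ differs from all earlier bits, put $w_{j+1}=w_ja_jw_j$. Otherwise, let $i<j$ be the last index with $a_i=a_j$, write $w_j=w_iv$, and put $w_{j+1}=w_jv$. By induction, $w_{j+1}$ begins with $w_ja_j$ and ends with $w_j$, and $|w_j|<2^j$. So these words form a tree.

Let $\Gamma_j$ contain, for each bit value used so far, the position $|w_i|$, where $i<j$ is the last index at which that value was used. We show by induction that $\Gamma_j$ is an attractor of $w_j$. An occurrence in $w_{j+1}$ that avoids the position $|w_j|\in\Gamma_{j+1}$ lies in the prefix copy or the suffix copy of $w_j$. Its word therefore has an occurrence in $w_j$ that meets $\Gamma_j$. The only position of $\Gamma_j$ that can be missing from $\Gamma_{j+1}$ is $|w_i|$, where $i<j$ is the last index with $a_i=a_j$. In the suffix copy of $w_j$, this position corresponds to $|w_j|$. Hence $\gamma(w_j)\le2$ for all $j$.

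Let $k=\lfloor(m-2)/3\rfloor$, and concatenate $k$ such trees of depth $\lfloor\log(N/k)\rfloor$, starting a fresh one after each leaf. The result has depth $\Omega(m\log N)$. Its leaves have length at most $N$ and satisfy $\gamma\le3k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(1) Apply Lemma~\ref{lem:tree} with $N=n$, and pad the leaves with zeros. The padded leaves are distinct members of $X$.

(2) Let $k$ be a constant to be chosen, and let $N=\lfloor n/k\rfloor$. If $\varepsilon$ is small enough in terms of $k$, Lemma~\ref{lem:tree} gives a tree of depth $D\ge c'm\log n$, where $c'>0$ is absolute. Choose $k>4A/c'$.

Start the predictor in any fixed state and feed it a uniformly random leaf. At each branching it errs with conditional probability at least $1/2$. By Hoeffding's inequality, it makes fewer than $D/4$ mistakes with probability at most $e^{-D/8}$. There are fewer than $2^{D/8}$ states of size at most $D/8-1$. So some leaf $w$ causes at least $D/4$ mistakes from every one of these states.

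The word $x=w^k0^{n-k|w|}$ belongs to $X$. If $S_\Pi(x)\le D/8-1$, then $M_\Pi(x)\ge kD/4>Am\log n$, contrary to the hypothesis.

(3) Let $D=\lfloor cm\log m\rfloor$ for a small constant $c$, and let $J=\lfloor\log(1+n/D)\rfloor\ge1$. Concatenate segments $j=0,\dots,J-1$, where segment $j$ consists of $D$ blocks $a\,0^{2^j-1}$, each with a freely chosen bit $a$. Pad the result with zeros to length $n$. An adversary forces $DJ=\Omega(B(n,m))$ mistakes. It remains to bound $\delta$.

Fix $\ell$, and consider the factors of length $\ell$ that start in segment $j$. From the start of this segment onward, the symbol $1$ occurs only at offsets divisible by $L=2^j$. If $L\ge\ell$, such a factor contains at most one $1$. So all these segments and the padding together contribute at most $\ell+1$ factors. If $\rho=\ell/L>1$, segment $j$ contributes at most
\[
\min\{DL,\ L\,2^{\lceil\rho\rceil}\}\le\ell\cdot\frac{\min\{D,2^{\rho+1}\}}{\rho}
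\]
factors. The values of $\rho$ form a geometric progression with ratio $2$. Those with $\rho\ge\frac12\log D$ contribute $O(\ell D/\log D)$ in all, and the others contribute $O(\ell\sqrt D)$. Hence $\delta=O(D/\log D)$, which is at most $m$ when $c$ is small and $m_0$ is large.
\end{proof}

\end{document}
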